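# Maximum of the Gaussian free field on supercritical percolation clusters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Gaussian free field on the infinite cluster of bond percolation on $\mathbb Z^2$, in a box with zero boundary condition. Schweiger and Zeitouni proved that, for $p$ sufficiently close to $1$, its maximum behaves as in a homogeneous medium. We determine the leading order of the maximum, the dimension of the high points and the wired cover time for every $p\in(1/2,1)$. The answers involve the effective conductivity and a second constant, the exponential decay rate of the local effective resistance, whose existence we prove. The homogeneous prediction turns out to be false, already at leading order, for all $p\in[0.9,0.99999]$.

## 1. Introduction

### 1.1. Model

Let $\omega$ be Bernoulli bond percolation on $\mathbb Z^2$ with parameter $p\in(1/2,1)$. Write $\mathbb P$ for its law, $q=1-p$, and $\mathcal C$ for the infinite cluster. Every open edge has unit resistance. Set $\Lambda_r(y)=\{x\in\mathbb Z^2:|x-y|_\infty\le r\}$ and $\Lambda_r=\Lambda_r(0)$.

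For finite $U\subset\mathbb Z^2$, the Gaussian free field $\phi^U$ vanishes on $\mathcal C\setminus U$, and its density on $\mathcal C\cap U$ is proportional to
$$\exp\Big(-\frac12\sum_{\{x,y\}\text{ open edge of }\mathcal C}(\phi(x)-\phi(y))^2\Big).$$
We write $\mathbf P,\mathbf E$ for its law and expectation given $\omega$. The variance $G_U(y)$ of $\phi^U(y)$ is the effective resistance between $y$ and $U^c$. We put $\phi=\phi^{\Lambda_N}$ and $M_N=\max_{\mathcal C\cap\Lambda_N}\phi$.

On large scales the cluster is described by its effective conductivity
$$\bar a=\inf_{\xi\in L^2(\mathbb P)}\mathbb E\sum_{i=1}^2\omega(0,e_i)\big(1_{i=1}+\xi\circ\tau_{e_i}-\xi\big)^2\in(0,p],\qquad g=\frac1{2\pi\bar a},\tag{1.1}$$
where $\tau$ denotes translation. A typical vertex has variance about $g\log N$, which suggests $M_N\approx2\sqrt g\log N$.

To describe atypical vertices, let $\rho_L(y)$ be the effective resistance between $y$ and $\Lambda_L(y)^c$. It is infinite if no open path joins them, and it depends only on edges with an endpoint in $\Lambda_L(y)$. We write $\rho_L=\rho_L(0)$.

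### 1.2. Results

Below, $\kappa=\kappa(p)\in(0,\infty)$ is the constant of Theorem 1.3.

**Theorem 1.1.** *For every $p\in(1/2,1)$ and almost every $\omega$,*
$$\frac{M_N}{\log N}\to m:=\begin{cases}2\sqrt g,&\kappa g\ge2,\\ \sqrt{2/\kappa}+g\sqrt{\kappa/2},&\kappa g<2,\end{cases}\qquad\text{in }L^2(\mathbf P).$$

In the second case $m>2\sqrt g$. The upper bound is proved in Section 4.4 and the lower bound in Section 5.

The constant $m$ is the positive solution of $I(m)=2$, where
$$I(u)=\max_{0\le\lambda\le\sqrt{2\kappa}}\Big(\lambda u-\frac{g\lambda^2}2\Big).$$
This function also counts the high points.

**Theorem 1.2.** *Let $\mathcal H_N(u)=\{y\in\mathcal C\cap\Lambda_N:\phi(y)\ge u\log N\}$. For $0<u<m$ and almost every $\omega$,*
$$\frac{\log|\mathcal H_N(u)|}{\log N}\to2-I(u)\quad\text{in }\mathbf P\text{-probability}.$$

Both theorems rest on the following one-point estimate, proved in Section 4.

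**Theorem 1.3.** *For every $p\in(1/2,1)$ there is $\kappa\in(0,\infty)$ such that, for every $B\ge2$,*
$$\mathbb P(t\le\rho_L<\infty)=e^{-\kappa t+o(t)}\qquad(t\to\infty),$$
*uniformly in $t^2\le L\le t^B$.*

In Section 6 we show that both cases of Theorem 1.1 occur.

**Theorem 1.4.** *If $0.9\le p\le0.99999$, then $\kappa g<2$, and so $m>2\sqrt g$. If $p$ is sufficiently close to $1$, then $\kappa g>2$.*

Finally, identify all vertices of $\mathcal C\setminus\Lambda_N$ to a single root and delete loops. Let $\tau_{\rm cov}$ be the cover time of the resulting graph by simple random walk started at the root.

**Corollary 1.5.** *Let $\nu$ be the probability that a given edge is an open edge of $\mathcal C$. For almost every $\omega$,*
$$\frac{\tau_{\rm cov}}{N^2(\log N)^2}\to8\nu m^2\quad\text{in probability}.$$

### 1.3. Historical survey

#### 1.3.1. Extrema of log-correlated fields

On the full lattice, the leading order of the maximum is due to Bolthausen, Deuschel and Giacomin [BDG], the dimension of the high points to Daviaud [Da], and convergence in law to Bramson, Ding and Zeitouni [BDZ]. Belius and Wu [BW] extended the first two results to Ginzburg–Landau fields, using Miller's harmonic coupling [M] and Kistler's $K$-level coarse-graining [K]. Tightness for those fields was then proved in [SWZ]. In these models the finest scales do not affect the leading order.

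#### 1.3.2. Percolation clusters

Abe [A] showed that the maximal effective resistance of the largest cluster in a box has order $\log N$. He deduced that its cover time has order $N^2(\log N)^2$ in the plane. Dario and Gu [DG] obtained sharp asymptotics for the potential kernel.

The closest work to ours is that of Schweiger and Zeitouni [SZ]. They found $p_0<1$ such that, for $p>p_0$,
$$M_N-2\sqrt g\log N+\tfrac34\sqrt g\log\log N$$
converges in law. The restriction on $p$ serves to make local defects rare, and it leaves the rest of the supercritical phase open. For $p>p_0$ their conclusion is much finer than Theorem 1.1. For the other values of $p$, to our knowledge, even the existence of $\lim M_N/\log N$ was unknown. Theorem 1.4 shows that their theorem cannot extend to all $p>1/2$, and that necessarily $p_0\ge0.99999$.

The two-case form of $m$ is familiar from branching random walks with a perturbed last generation [BG]. A relative of Theorem 1.3 is the upper tail rate function for the chemical distance, obtained in dimensions $d\ge3$ by Dembin and Nakajima [DN].

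### 1.4. Proof strategy

We use the scheme of [BW]. The field at a point is split into finitely many increments of harmonic averages, and homogenization gives their exponential moments to leading order. A first moment yields the upper bound. A truncated second moment, followed by bootstrapping over disjoint boxes, yields the lower bound.

In [BW] the last increment is discarded by the Brascamp–Lieb inequality. Here it contains the resistance of a possible trap, which can be of order $\log N$, and we need its exact exponential rate.

That rate is not given by a direct subadditivity argument. A trap may spiral around its tip, so two traps cannot simply be put in series, and different parts of a trap may share closed edges, so they cannot be pulled apart. Instead we cut a trap into disjoint regions, at a negligible cost, and multiply exponential moments. Jones's traveling salesman theorem provides a scale at which the trap is nearly straight, except in squares of small total perimeter. Each region is then rewired into a two-terminal resistor, and such resistors can be put in series.

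### 1.5. Open questions

We do not determine the sign of $\kappa g-2$ for $p<0.9$, nor whether it changes only once. We also do not obtain lower order terms or a limit law for $M_N$. When $\kappa g<2$, these should depend on the subexponential corrections in Theorem 1.3.

## 2. Tools

Constants $C,c$ may depend on $p$. Any dependence on the parameter $K$ used later is shown by a subscript.

### 2.1. The potential kernel

**Theorem 2.1** ([DG, Theorem 2]). *There are $C,s>0$ and random variables $S(y),T(y)$, with $\mathbb P(S(y)\ge R)\le Ce^{-R^s/C}$, such that almost surely the following holds. For every $y\in\mathcal C$ there is a function $\mathfrak a_y$ on $\mathcal C$ with*
$$\mathfrak a_y(y)=0,\qquad\sum_{x':\,\{x,x'\}\text{ open}}(\mathfrak a_y(x')-\mathfrak a_y(x))=1_{x=y},$$
*and*
$$\big|\mathfrak a_y(x)-g\log|x-y|-T(y)\big|\le C\qquad\text{for }x\in\mathcal C,\ |x-y|\ge S(y).$$

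In [DG] the coefficient of the logarithm is $1/(\pi\theta\sigma^2)$, where $\theta$ is the density of $\mathcal C$ and $\sigma^2$ is the diffusivity of the variable speed walk. The variational formula for $\sigma^2$ [DFGW] gives $\theta\sigma^2=2\bar a$. Finite clusters do not contribute to (1.1), because on them $\xi$ can cancel the linear term.

### 2.2. Walls and random paths

Join two faces of $\mathbb Z^2$ when their common edge is closed. We call the resulting components *walls*. The size $|W|$ of a wall is its number of faces. An edge *borders* $W$ if it is a side of one of these faces, so at most $4|W|$ edges border $W$. A path *crosses* $W$ if it uses a closed edge between two faces of $W$.

Since $q<1/2$, there is $c_0=c_0(p)>0$ such that a given face lies in a wall of size at least $s\ge2$ with probability at most $e^{-c_0s}$ [G, Theorem 6.75]. Counting trees bounds this probability by $(16q)^{s-1}$, so we may take $c_0\to\infty$ as $p\to1$.

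Whenever we study $\rho_L$, we declare open all edges with no endpoint in $\Lambda_L$. This does not change $\rho_L$, and it can only shrink walls. Let $\Sigma$ be the total size of the walls of size at least $(\log t)^2$.

**Lemma 2.2.** *If $L\le t^B$ and $t$ is large, then $\mathbb E e^{c_0\Sigma/2}\le2$.*

*Proof.* Sum over one representative face and the size of each wall counted in $\Sigma$. Distinct walls occur disjointly, so the BK inequality gives
$$\mathbb Ee^{c_0\Sigma/2}\le\Big(1+\sum_{s\ge(\log t)^2}e^{-c_0s/2}\Big)^{CL^2}\le2.\qquad\square$$

**Lemma 2.3.** *Let $\pi$ be any lattice path between two vertices of the same open cluster. These vertices are joined by an open path, each edge of which lies in $\pi$ or borders a wall crossed by $\pi$.*

*Proof.* View paths as unit flows, and let $\pi_0$ be an open path with the same endpoints. Then $\pi-\pi_0=\sum_fn_f\,\partial f$ for integers $n_f$, where $\partial f$ is the unit circulation around the face $f$. Subtract from $\pi$ the terms $n_f\,\partial f$ for which $f$ lies in a wall crossed by $\pi$. The result is a unit flow with the same source and sink.

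The two faces at a closed edge lie in the same wall, and $\pi_0$ vanishes on that edge. Hence the new flow vanishes on every closed edge. Its support contains the required path. $\square$

Suppose that $\rho_L<\infty$, and let $\pi$ be a random lattice path from $0$ to $\Lambda_L^c$. Let $\alpha(e)$ be the probability that $e$ lies in $\pi$ or borders a wall crossed by $\pi$. Average the unit flows along the simple open paths supplied by Lemma 2.3. Thomson's principle gives
$$\sqrt{\rho_L}\le\|\alpha\|:=\Big(\sum_e\alpha(e)^2\Big)^{1/2}.\tag{2.1}$$

We turn a segment or ray into a lattice path by listing the vertices whose unit squares it visits. The *fan* from $x$ is the ray from $x$ in a uniform direction, stopped on leaving $\Lambda_L$. For $s\ge1$, it passes within distance $s$ of a point $z$ with probability at most
$$C\min\{1,s/|z-x|\}.\tag{2.2}$$

Apply (2.1) to the fan from $0$, treating separately the walls of size below and above $(\log t)^2$. We get $\sqrt{\rho_L}\le C(\log t)^2\sqrt{\log L}+\sqrt{4\Sigma}$. By Lemma 2.2, for $L\le t^B$ and large $t$,
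$$\mathbb P(t\le\rho_L<\infty)\le\mathbb P(\Sigma\ge t/5)\le2e^{-c_0t/10}.\tag{2.3}$$

### 2.3. The traveling salesman theorem

For a square $Q$ of side $D$, let $3Q$ be the concentric square of side $3D$. For $\Gamma\subset\mathbb R^2$, define $\beta_\Gamma(Q)$ so that $D\beta_\Gamma(Q)$ is the least width of a strip containing $\Gamma\cap3Q$.

**Theorem 2.4** (Jones [J]). *There is an absolute constant $C$ such that, for every compact connected $\Gamma\subset\mathbb R^2$,*
$$\sum_{Q\text{ dyadic}}\beta_\Gamma(Q)^2\,\mathrm{side}(Q)\le C\,\mathrm{length}(\Gamma).$$

## 3. Harmonic averages

Fix $B\ge3$ with $Bs>2$, where $s$ is as in Theorem 2.1. Put $\ell=\lceil\log_2N\rceil^B$.

**Lemma 3.1.** *Almost surely, the following holds for all large $N$. Let $y\in\mathcal C\cap\Lambda_N$ and $R\ge\ell$. Let $U\ni y$ be a box whose outer boundary vertices are all at distance between $R/2$ and $4R$ from $y$. Then*
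$$G_U(y)=g\log(R/\ell)+\rho_\ell(y)+O(1).$$

*Proof.* By Borel–Cantelli, eventually $S(y)\le\ell/2$ throughout $\mathcal C\cap\Lambda_N$. The Green function of $U$ with pole $y$ equals the harmonic extension of $\mathfrak a_y$ from $U^c$, minus $\mathfrak a_y$. Hence $G_U(y)=g\log R+T(y)+O(1)$. Subtract the same formula for $U=\Lambda_\ell(y)$. $\square$

Fix integers $K$ and $1\le k\le K-5$, and set
$$r_j=N^{1-(j+4)/K},\qquad0\le j\le k.$$
Let $U=\Lambda_{r_0}(z)\subset\Lambda_N$ and $y\in\mathcal C\cap\Lambda_{r_0/2}(z)$. For $1\le j\le k$, let $X_j(y)$ be the average of $\phi^U$ under the harmonic measure of the cluster on the outer boundary of $\Lambda_{r_j}(y)$, seen from $y$. Put $X_0(y)=0$, $X_{k+1}(y)=\phi^U(y)$ and
$$Y_j(y)=X_{j+1}(y)-X_j(y),\qquad0\le j\le k.$$

**Lemma 3.2.** *Almost surely, the following holds for large $N$, uniformly in $U,y,y'$.*

*(i) The $Y_j(y)$ are independent centered Gaussians, with variances*
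$$v_j(y)=\frac gK\log N+O(1)\quad(j<k),\qquad v_k(y)=g\log(r_k/\ell)+\rho_\ell(y)+O(1).$$

*(ii) Suppose that $1\le i\le k$ and $3r_i<|y-y'|_\infty\le3r_{i-1}$. Then the variables $Y_j(y)$, $j\notin\{i-2,i-1\}$, and $Y_j(y')$, $j\ge i$, are jointly independent.*

*Proof.* By the Gibbs–Markov property, $X_j(y)$ is the conditional mean of $\phi^U(y)$ given the field outside $\Lambda_{r_j}(y)$. These conditional means form a Gaussian martingale, and Lemma 3.1 gives the variances. This proves (i).

For (ii), the boxes $\Lambda_{r_i}(y)$ and $\Lambda_{r_i}(y')$ are disjoint and not adjacent. The increments with $j\ge i$ are functions of the zero boundary parts of the field in these two boxes. Those parts are independent of each other and of the field outside the boxes. The $Y_j(y)$ with $j\le i-3$ depend only on the field outside $\Lambda_{r_{i-2}}(y)$, which contains both boxes. $\square$

## 4. Pointwise distribution of the resistance

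A *piece* of a finite set $U\subset\mathbb Z^2$ is a component of the graph formed by $U$ and the open edges with both ends in $U$. Let $\partial U$ be the set of vertices of $U$ with a lattice neighbor outside $U$.

For a piece $P$, let $R(P)$ be the largest effective resistance in $P$ between two vertices of $P\cap\partial U$, with $R(P)=0$ if there are none. We call a maximizing pair its *terminals*. Set
$$\mathcal R(U)=\sum_PR(P).$$

### 4.1. Resistors in series

Take a rectangle $\Lambda$, and non-corner vertices $x^-,x^+$ at the same height on its left and right sides. Let $E(\Lambda,x^\pm,s)$ be the event that some piece $P$ satisfies $P\cap\partial\Lambda=\{x^-,x^+\}$ and $R(P)\ge s$. Define
$$\kappa=\inf_{\Lambda,\,x^\pm,\,s>0}\ -\frac1s\log\big(p\,\mathbb P(E(\Lambda,x^\pm,s))\big).\tag{4.1}$$
A straight open path shows that $\kappa<\infty$.

**Lemma 4.1.** *Uniformly in $L\ge t^2$, we have $\mathbb P(t\le\rho_L<\infty)\ge e^{-\kappa t-o(t)}$. Moreover $\kappa\ge c_0/10$.*

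*Proof.* Fix $\Lambda,x^\pm,s$. Place $n=\lceil t/s\rceil$ translates of $\Lambda$ side by side, with the first $x^-$ at the origin. We impose three conditions:

- the event $E$ occurs in each translate, and the edge to the right of each $x^+$ is open;
- the edge to the left of the origin is closed;
- the right endpoint of the last of these open edges is joined to infinity in the half-plane beyond the last rectangle.

The last condition has positive probability, since the half-plane has critical point $1/2$ [G]. All three hold with probability at least $c(p\,\mathbb P(E))^n$. They imply $ns\le\rho_L<\infty$ when $t$ is large. Now optimize in (4.1). The second claim follows from (2.3). $\square$

The next lemma puts all the pieces of a rectangle in series, at a cost proportional to its perimeter.

**Lemma 4.2.** *If the rectangle $\Lambda$ has side lengths between $2$ and $n$, then*
$$\mathbb P(\mathcal R(\Lambda)\ge s)\le e^{Cn-\kappa s}\qquad(s>0).$$

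*Proof.* Let ring $j$ be the boundary cycle of the rectangle obtained by enlarging $\Lambda$ by $j$ on every side. Fix a configuration in $\Lambda$ with $\mathcal R(\Lambda)\ge s$, and consider the pieces with $R(P)>0$. Draw a straight outward ray from each terminal. Number the terminals $z_1,\dots,z_{2h}$ in the cyclic order of these rays.

For each $i$, join $z_{2i-1}$ to $z_{2i}$ along ring 1, and call this path a cap. The caps are disjoint. Together with the pieces, they form disjoint cyclic chains.

Remove one cap from each chain, say the caps with indices $i_1<\dots<i_l$. The $j$th chain now has ends $z_{2i_j-1}$ and $z_{2i_j}$. For $j<l$, join $z_{2i_j}$ to $z_{2i_{j+1}-1}$ along their rays and ring 2. These paths are disjoint from one another and from the remaining caps. We obtain a single chain through all the pieces.

Extend its two ends along their rays to ring 3. Rings 3 and 4, with the edges between them, form a 2-connected graph. By Menger's theorem, the two ends can be continued disjointly to two prescribed non-corner vertices of ring 4, at the same height on its left and right sides. One more step leads to vertices $x^\pm$ of ring 5.

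Let $\Lambda'$ be the rectangle bounded by ring 5. Open the paths just described, and close all other edges of $\Lambda'$ that are not edges of $\Lambda$. This prescribes at most $Cn$ edges. The pieces are now in series, so $E(\Lambda',x^\pm,s)$ occurs. Therefore
$$e^{-Cn}\,\mathbb P(\mathcal R(\Lambda)\ge s)\le\mathbb P(E(\Lambda',x^\pm,s))\le p^{-1}e^{-\kappa s}.\qquad\square$$

For integers $1\le w\le d$ with $d\ge2$, a *tube* is a set
$$U=\{x\in\mathbb Z^2:x_1\in J,\ |x_2-h(x_1)|\le2w\},\tag{4.2}$$
or such a set with the coordinates exchanged. Here $J$ is an interval of $d$ integers and $h$ is affine with slope in $[-1,1]$.

The *rim* of $U$ consists of the highest and lowest vertex in each column. Every vertex of $\partial U$ lies on the rim or in an end column. A piece is *leaky* if it meets the rim. Let $\mathcal R^\circ(U)$ be the sum of $R(P)$ over the non-leaky pieces. Let $\mathcal R^+(U)$ be $\mathcal R^\circ(U)$ plus the largest sum of $R(P)$ over at most six leaky pieces.

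**Lemma 4.3.** *For every tube and every $s>0$,*
$$\mathbb P(\mathcal R^\circ(U)\ge s)\le e^{Cw-\kappa s},\qquad\mathbb P(\mathcal R^+(U)\ge s)\le e^{Cd-\kappa s}.$$

*Proof.* Stack $n=\lceil d/w\rceil$ disjoint vertical translates of $U$ in a rectangle $\Lambda$ with columns $J$ and height at most $Cd$. Their non-leaky pieces are pieces of $\Lambda$, with terminals in $\partial\Lambda$. By independence and Lemma 4.2,
$$\mathbb P(\mathcal R^\circ(U)\ge s)^n\le\mathbb P(\mathcal R(\Lambda)\ge ns)\le e^{Cd-\kappa ns}.$$
This gives the first bound.

For the second, let $\Lambda$ be the smallest rectangle containing $U$, and fix the configuration in $U$. At most twelve of the terminals counted in $\mathcal R^+(U)$ lie on the rim. Extend each of them by an open vertical segment, away from $U$, to $\partial\Lambda$. Close all other edges of $\Lambda$ that leave $U$ or meet these segments. This prescribes at most $Cd$ edges, none of them an edge of $U$, and gives $\mathcal R(\Lambda)\ge\mathcal R^+(U)$. Apply Lemma 4.2. $\square$

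### 4.2. Decomposition of a trap

A *scheme* is a family of disjoint *regions* in $\Lambda_L$, each of one of three types.

| Region $U$ | Value | Cost |
|---|---|---|
| square of side $d$ | $\mathcal R(U)$ | $d$ |
| tight tube | $\mathcal R^\circ(U)$ | $w$ |
| leaky tube | $\mathcal R^+(U)$ | $d$ |

The words tight and leaky are labels that form part of the scheme. The value and cost of a scheme are the sums over its regions. Thus the cost is deterministic, while the value depends on $\omega$.

**Proposition 4.4.** *Fix $A\ge1$, $B\ge2$ and a power of two $K\ge16$. For large $t$ and $t^2\le L\le t^B$, there is a deterministic collection of $e^{o(t)}$ schemes, each with $o(t)$ regions and cost at most $CAt/K$, with the following property. If $\Sigma\le At$ and $\rho_L<\infty$, then the value $\mathcal V$ of one of these schemes satisfies*
$$\sqrt{\rho_L}\le\sqrt{\mathcal V}+C\sqrt{At/K}.$$
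*The constant $C$ does not depend on $A$, $B$ or $K$.*

*Proof.* Fix a configuration with $\Sigma\le At$ and $\rho_L<\infty$.

**Step 1: three classes of walls.** The $K$ intervals $[b,b^{10})$, with $b=t^{10^{-j}}$ and $2\le j\le K+1$, are disjoint and lie above $(\log t)^2$. Choose $b$ so that the walls with size in $[b,b^{10})$ have total size at most $At/K$. Call these walls *medium*, and call the others *small* or *large* according to their size.

Draw the dual edges of the large walls in the plane. This set has length at most $2At$ and at most $At/b^{10}$ components. As long as two components are within distance $b^{10}$, join them by a shortest segment. The final set $\Gamma$ has length at most $3At$. Its components have length at least $b^{10}-1$ and mutual distances greater than $b^{10}$.

**Step 2: choice of a grid.** Translate the dyadic grid by $(\frac12,\frac12)+v$. Here $v$ is uniform in $\{0,\dots,2^n-1\}^2$, for some $n$ with $2^n\ge b^6$. Independently, choose $D$ uniformly among the powers of two in $[b^5,b^6]$. Set
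$$d=D/K,\qquad w=D/K^2.$$
We call the grid squares of side $D$ *squares*, and those of side $d$ *cells*.

A cell is *marked* if it contains a vertex within distance $3$ of $\Gamma$. Since every component of $\Gamma$ is long,
$$\text{there are at most }CAt/d\text{ marked cells, lying in at most }CAt/D\text{ squares}.\tag{4.3}$$

A square $Q$ is *flat* if $\beta_\Gamma(Q)\le K^{-2}$. Each $3Q$ meets at most one component of $\Gamma$. Applying Theorem 2.4 to each component shows that the mean of $D\cdot\#\{\text{non-flat squares}\}$ is at most $CK^4At/\log b=o(t)$.

A cell is *peripheral* if it lies in the two outermost layers of cells of its square. Given $D$ and the grid of cells, each cell is peripheral with probability at most $8/K$. We can therefore fix $v$ and $D$ so that
$$KD\cdot\#\{\text{non-flat squares}\}+d\cdot\#\{\text{marked peripheral cells}\}\le CAt/K.\tag{4.4}$$

**Step 3: regions and blocks.** Let $Q$ be a flat square containing a marked cell. After exchanging the coordinates in $Q$ if necessary,
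$$\Gamma\cap3Q\subset\{|x_2-h(x_1)|\le w\}$$
for an affine $h$ with slope in $[-1,1]$. Flatness gives this with $w/\sqrt2$ in place of $w$. So we may round the slope to $t^{-1}\mathbb Z$, and the value at one column of $Q$ to an integer.

Call a column of cells of $Q$, with horizontal range $J$, *good* if
$$\{x\in\mathbb Z^2:x_1\in J,\ |x_2-h(x_1)|\le3w\}\subset Q.\tag{4.5}$$
For each good column, declare the tube (4.2) a region. Among the vertices of all good columns of $Q$, those above the tubes form one *free block* $F_Q^+$. Those below form another, $F_Q^-$.

Every cell in the plane that is not in a good column is declared a region if it is marked, and a free block otherwise. Regions and free blocks partition $\mathbb Z^2$.

In a flat square, a marked cell outside the good columns is peripheral. Indeed, the set in (4.5) meets that cell, leaves $Q$, and has height less than $2d$. So by (4.4), the cells declared regions have total cost at most $CAt/K$. By (4.3) there are at most $CAt/d$ tubes, and their costs $w$ also sum to at most $CAt/K$.

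Each free block lies in a convex set $H$ such that
$$\operatorname{diam}H\le3D,\qquad H\text{ contains a disc of radius }d/4,\qquad\operatorname{dist}(H,\Gamma)\ge2.\tag{4.6}$$
For an unmarked cell, take the convex hull of its vertices. For $F_Q^+$, take $H=2Q\cap\{x_2\ge h(x_1)+2w\}$. If $x\in F_Q^+$, this set contains the disc of radius $D/8$ around $x+(0,D/4)$. The block $F_Q^-$ is symmetric.

A *block* is either a free block or a piece of a region.

**Step 4: a chain of blocks.** Let $r=\lfloor tb\rfloor$. For $1\le k\le r$, choose $y_k$ in the open cluster of $0$ with $|y_k|_\infty=k$. Let $\chi_k(W)$ be the probability that the fan from $y_k$ crosses $W$. By (2.2), $\sum_k\chi_k(W)^2\le C|W|$. So for some $k$,
$$\sum_{W\text{ large}}|W|\,\chi_k(W)^2\le C(At)^2/r=o(t).\tag{4.7}$$
Put $y=y_k$.

Apply Lemma 2.3 to a shortest lattice path from $0$ to $y$, and call the resulting open path $\gamma$. Detours around walls of size less than $D$ stay within distance $D+2$ of the original path. The other walls have total size at most $At$, and so come near at most $CAt/D$ squares. Hence $\gamma$ visits at most $Cr/D$ squares, all contained in $\Lambda_L$. From now on we keep only the regions and blocks in these squares.

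Call two blocks adjacent in either of the following cases:

- an open edge joins them;
- one of them is free, and they are joined by an edge that does not cross a large wall.

The path $\gamma$ shows that the blocks containing $0$ and $y$ are connected in this graph. Take a shortest chain between them, and fix a linking edge for each consecutive pair.

Any given block is adjacent to at most three blocks of a shortest chain. A leaky piece of a tube in $Q$ is adjacent to $F_Q^+$ or $F_Q^-$, through a vertical edge at the rim. Thus the chain contains at most six leaky pieces in each square.

Label a tube leaky if it contains a leaky piece of the chain, and tight otherwise. This defines our scheme. By (4.3), the leaky tubes cost at most $6d\cdot CAt/D\le CAt/K$. So the whole scheme costs at most $CAt/K$.

Consider a piece in the chain other than the first or last block. Its linking edges leave its region $U$, so it is entered and exited at vertices of $\partial U$. The resistance between these vertices is at most $R(P)$. The first and last blocks, if they are pieces, have resistance diameter at most $Cd^2=o(t)$. Hence the resistances of all pieces in the chain, from entrance to exit, sum to at most $\mathcal V+o(t)$.

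The chain contains at most $4d$ such intermediate pieces per cell and at most $Cw$ per tube. So it contains at most $CAt/K$ pieces.

**Step 5: a random path.** We construct a path from $0$ to $y$ by following the chain and its linking edges.

In a piece, we use a random open path that contains each edge with probability equal to the absolute value of the unit current from entrance to exit. Such a path exists because the current is acyclic [LP, Chapter 3].

In a free block, we go straight from the entrance to a uniform point of the disc in (4.6), and then straight to the exit. We call this path, together with the linking edges of the block, a *connector*. By (4.6) and the definition of adjacency, connectors cross no large wall. The directions of both segments have densities bounded by $C_K$, so (2.2) holds for them with $C_K$ in place of $C$.

From $y$ we continue with the fan. The function $\alpha$ in (2.1) is then at most $\alpha_1+\alpha_2+\alpha_3+\alpha_4$, where the four terms are as follows.

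1. The function $\alpha_1$ is the absolute current on the pieces, and equals $1$ on the edges linking two pieces. All these edges are open, so they cross no wall. By Step 4,
$$\|\alpha_1\|^2\le\mathcal V+CAt/K.$$

2. The number $\alpha_2(e)$ is the probability that a connector or the fan passes within distance $b+2$ of $e$. This accounts for these paths and for the small walls they cross. There are at most $C_Kr/D$ connectors, and each edge is within reach of at most $C_K$ of them. By (2.2), and since $D\ge b^5$,
$$\|\alpha_2\|^2\le C_K\frac rD\,b^2\log t+Cb^2\log L=o(t).$$

3. The function $\alpha_3$ is the indicator of the edges bordering medium walls. Thus $\|\alpha_3\|^2\le4At/K$.

4. The number $\alpha_4(e)$ is the sum of $\chi_k(W)$ over the large walls bordered by $e$, of which there are at most two. By (4.7), $\|\alpha_4\|^2=o(t)$.

The required inequality follows from (2.1) and the triangle inequality.

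**Step 6: counting.** Let $\eta=10^{-K-1}$. Our scheme has at most $CAt/d\le t^{1-\eta}$ regions. Because we rounded $h$, each region and its label come from a deterministic list of size $t^{O(1)}$. Take the collection of all schemes with at most $t^{1-\eta}$ regions from this list and cost at most $CAt/K$. It has $\exp(O(t^{1-\eta}\log t))$ members. $\square$

### 4.3. Proof of Theorem 1.3

Lemma 4.1 gives the lower bound on the probability, and shows that $\kappa>0$.

For the upper bound, fix $A\ge1$ with $c_0A/2>\kappa$, and let $0<\mu<\kappa$. By Lemmas 4.2 and 4.3, a region with value $V$ and cost $n$ satisfies
$$\mathbb Ee^{\mu V}\le\frac\kappa{\kappa-\mu}\,e^{Cn}.$$
In a fixed scheme, the values of different regions are independent. So every scheme in Proposition 4.4 satisfies
$$\mathbb Ee^{\mu\mathcal V}\le e^{CAt/K+o(t)}.$$

If $t\le\rho_L<\infty$ and $\Sigma\le At$, then one of these schemes has $\mathcal V\ge t(1-C\sqrt{A/K})$. Lemma 2.2 and a union bound give
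$$\mathbb P(t\le\rho_L<\infty)\le2e^{-c_0At/2}+\exp\Big(-\mu t\big(1-C\sqrt{A/K}\big)+CAt/K+o(t)\Big).$$
Let $t\to\infty$, then $K\to\infty$, and finally $\mu\uparrow\kappa$. $\square$

### 4.4. Proof of the upper bound

**Proposition 4.5.** *Almost surely, $\max_{y\in\mathcal C\cap\Lambda_N}G_{\Lambda_N}(y)=O(\log N)$, and for every $u>0$,*
$$\mathbf E|\mathcal H_N(u)|\le N^{2-I(u)+o(1)}.$$

*Proof.* First let $N$ run through the powers of two, and put $t_0=(3/\kappa)\log N$. For each $\varepsilon>0$, Theorem 1.3 applies with $L=\ell$ and $\varepsilon\log N\le t\le t_0$. It gives
$$\mathbb P(t_0\le\rho_\ell<\infty)\le N^{-3+o(1)},\qquad\mathbb E\big[e^{\kappa\rho_\ell};\rho_\ell\le t_0\big]\le N^{o(1)}.$$
By Markov's inequality and Borel–Cantelli, almost surely
$$\max_{y\in\mathcal C\cap\Lambda_N}\rho_\ell(y)=O(\log N),\qquad\sum_{y\in\mathcal C\cap\Lambda_N}e^{\kappa\rho_\ell(y)}\le N^{2+o(1)}.$$
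These bounds extend to all $N$, because $\ell$ is constant on $(2^{j-1},2^j]$.

Since $\Lambda_N\subset\Lambda_{2N}(y)$, Lemma 3.1 gives $G_{\Lambda_N}(y)\le g\log N+\rho_\ell(y)+O(1)$. This proves the first claim. For $0\le\lambda\le\sqrt{2\kappa}$ it also gives
$$\sum_{y\in\mathcal C\cap\Lambda_N}\mathbf Ee^{\lambda\phi(y)}=\sum_ye^{\lambda^2G_{\Lambda_N}(y)/2}\le N^{2+g\lambda^2/2+o(1)}.$$
Multiply by $N^{-\lambda u}$ and optimize over $\lambda$. $\square$

## 5. Proof of the lower bound

Fix $0<u<m$, and set
$$\lambda=\min\{u/g,\sqrt{2\kappa}\},\qquad a=u/\lambda-g\ge0.$$
Either $a=0$ or $\lambda^2=2\kappa$. Hence
$$u=\lambda(g+a),\qquad I(u)=\kappa a+\tfrac12\lambda^2(g+a)<2.\tag{5.1}$$
We will look for high points among vertices with local resistance at least $a\log N$.

Take $K$ large. Let $k$ be the largest integer with $2(1-(k+4)/K)>\kappa a$, and use the radii $r_j$ of Section 3. Then $1\le k\le K-5$ and $2k/K\ge2-\kappa a-10/K$.

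### 5.1. Second moment argument

**Lemma 5.1.** *Almost surely, for large $N$, every box $\Lambda_{r_k}(x)\subset\Lambda_N$ contains a vertex $y\in\mathcal C$ with $\rho_\ell(y)\ge a\log N$.*

*Proof.* Such a box contains at least $c(r_k/\ell)^2$ vertices for which the events $\{a\log N\le\rho_\ell(y)<\infty\}$ are independent. Each event has probability at least $N^{-\kappa a-o(1)}$. For $a>0$ this is Theorem 1.3, and for $a=0$ it follows from $\mathbb P(0\in\mathcal C)>0$.

By the choice of $k$, all these events fail with probability at most $\exp(-N^\varepsilon)$, for some $\varepsilon>0$. Also, a finite cluster reaches distance $\ell$ from a given vertex with probability at most $Ce^{-c\ell}$, since it is surrounded by a wall of size at least $\ell$. Apply a union bound and Borel–Cantelli. $\square$

**Proposition 5.2.** *For $K$ large and almost every $\omega$, the following holds for all large $N$ and all $U=\Lambda_{r_0}(z)\subset\Lambda_N$. With $\mathbf P$-probability at least $N^{-7/K}$,*
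$$\#\big\{y\in\mathcal C\cap\Lambda_{r_0/2}(z):\phi^U(y)\ge(u-5\lambda g/K)\log N\big\}\ge N^{2-I(u)-11/K}.$$

*Proof.* Place boxes of radius $r_k$ in $\Lambda_{r_0/2}(z)$, with centers on a grid of spacing $10\lceil r_k\rceil$. Choose one vertex in each by Lemma 5.1. The resulting set $\mathcal X$ has $|\mathcal X|\asymp N^{2k/K}$, and its points are more than $3r_k$ apart in $|\cdot|_\infty$.

Put $\bar v_j=(g/K)\log N$ for $j<k$, and $\bar v_k=g\log r_k+a\log N$. Define
$$J(y)=\bigcap_{j=0}^k\Big\{Y_j(y)\ge\lambda\sqrt{v_j(y)\bar v_j}\Big\},\qquad Z=\sum_{y\in\mathcal X}1_{J(y)}.$$
By Lemma 3.2, $v_j(y)\ge(1-o(1))\bar v_j$. Since $\sum_j\bar v_j=(g+a-4g/K)\log N$, the event $J(y)$ implies $\phi^U(y)\ge(u-5\lambda g/K)\log N$.

The $j$th event in $J(y)$ has probability $p_j=\exp(-\lambda^2\bar v_j/2+o(\log N))$, which does not depend on $y$. By independence and (5.1),
$$\mathbf EZ=|\mathcal X|\prod_jp_j\ge N^{2-I(u)-10/K-o(1)}.$$
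This tends to infinity if $K$ is large.

Suppose that $3r_i<|y-y'|_\infty\le3r_{i-1}$, where $1\le i\le k$. Drop the conditions on $y'$ at levels $j<i$, and those on $y$ at levels $i-2$ and $i-1$. The remaining conditions are independent by Lemma 3.2(ii). We have dropped at most $i+2$ conditions. Each has probability at least $N^{-2/K-o(1)}$, because $g\lambda^2/2<2$. Thus
$$\mathbf P(J(y)\cap J(y'))\le N^{2(i+2)/K+o(1)}\Big(\prod_jp_j\Big)^2.$$
There are at most $CN^{-2(i-1)/K}|\mathcal X|^2$ such pairs. Summing over $i$ yields
$$\mathbf EZ^2\le\mathbf EZ+N^{6/K+o(1)}(\mathbf EZ)^2.$$
The Paley–Zygmund inequality gives $\mathbf P(Z\ge\mathbf EZ/2)\ge N^{-6/K-o(1)}$. $\square$

### 5.2. Bootstrapping

Place at least $cN^{8/K}$ disjoint, non-adjacent boxes $U=\Lambda_{r_0}(z)$ in $\Lambda_N$. In each one write $\phi=\phi^U+h^U$, where $h^U$ is the harmonic extension of the values of $\phi$ outside $U$. The fields $\phi^U$ are independent. So, with probability at least $1-\exp(-cN^{1/K})$, the event of Proposition 5.2 occurs in some box.

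For $y\in\mathcal C\cap\Lambda_{r_0/2}(z)$, Lemma 3.1 gives
$$\operatorname{Var}h^U(y)=G_{\Lambda_N}(y)-G_U(y)\le(4g/K)\log N+O(1).$$
The trap resistance cancels in this difference. By a union bound, all these values $h^U(y)$ exceed $-5\sqrt{g/K}\log N$, except with probability $O(N^{2-25/8})$. Consequently,
$$\mathbf P\Big(\big|\mathcal H_N\big(u-5\lambda g/K-5\sqrt{g/K}\big)\big|\ge N^{2-I(u)-11/K}\Big)\to1.\tag{5.2}$$

### 5.3. High points, maximum and cover time

*Proof of Theorem 1.2.* The upper bound follows from Proposition 4.5 and Markov's inequality. For the lower bound, apply (5.2) with some $u'\in(u,m)$ in place of $u$, and with $K$ large. Then let $u'\downarrow u$ and use the continuity of $I$. $\square$

*Proof of Theorem 1.1.* By Theorem 1.2, $\mathcal H_N(u)$ is nonempty with probability tending to one when $0<u<m$. When $u>m$ we have $I(u)>2$, and Proposition 4.5 shows that $\mathcal H_N(u)$ is empty with probability tending to one. Thus $M_N/\log N\to m$ in probability.

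All variances of $\phi$ are $O(\log N)$, so Gaussian concentration gives $\operatorname{Var}M_N=O(\log N)$. The convergence therefore holds in $L^2$. $\square$

*Proof of Corollary 1.5.* We use Zhai's theorem [Z, Theorem 1.1]. Consider a finite connected network with unit conductances and edge set $E$. Let $M$ be the expected maximum of its free field pinned at the starting vertex, and let $R$ be its maximal effective resistance. Then, for $x\ge C$,
$$\big|\tau_{\rm cov}-|E|M^2\big|\le|E|\big(\sqrt{xR}\,M+xR\big)$$
with probability at least $1-Ce^{-cx}$.

In our case $M\sim m\log N$ by Theorem 1.1, and $R=O(\log N)$ by Proposition 4.5. The ergodic theorem gives $|E|\sim8\nu N^2$. Take $x=\sqrt{\log N}$. $\square$

## 6. The two phases

**Lemma 6.1.** *We have $\kappa\le\mathcal L(q):=\log\dfrac1{q(1-q)}$.*

*Proof.* In an $n\times n$ square, open a path that visits every vertex row by row, and close the remaining $(n-1)^2$ edges. Then $\mathcal R=n^2-1$. Lemma 4.2 gives
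$$p^{n^2-1}q^{(n-1)^2}\le e^{Cn-\kappa(n^2-1)}.$$
Let $n\to\infty$. $\square$

**Lemma 6.2.** *For $q<1/3$,*
$$\frac1{\bar a}\le\Theta(q):=1+\frac{8q(1+3q)}{(1-3q)^3}.$$

*Proof.* Identify faces with their centers. Let $\Psi(f)$ be the second coordinate of the barycenter of the wall containing $f$, and put $\chi(f)=\Psi(f)-f_2$. The field $\chi$ is stationary.

A wall containing two distinct faces has size at least two. Using Jensen's inequality, lattice symmetry and a count of self-avoiding dual paths, we get
$$\mathbb E\chi(f)^2\le\frac14\sum_{f'}|f'-f|^2\,\mathbb P(f,f'\text{ lie in one wall})\le\sum_{n\ge1}n^23^{n-1}q^n=\frac{q(1+3q)}{(1-3q)^3}.$$

For an oriented edge $e$, let $j(e)$ be the value of $\Psi$ on its left minus the value on its right. This flow is stationary and divergence free, and it vanishes on closed edges. Moreover $j(0,e_i)$ equals $1_{i=1}$ plus a difference of two values of $\chi$. Hence
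$$\mathbb Ej(0,e_i)=1_{i=1},\qquad\mathbb E\sum_ij(0,e_i)^2\le1+8\,\mathbb E\chi^2\le\Theta(q).$$
For any $\xi\in L^2(\mathbb P)$, summation by parts gives
$$1=\mathbb E\sum_ij(0,e_i)\,\omega(0,e_i)\big(1_{i=1}+\xi\circ\tau_{e_i}-\xi\big).$$
The Cauchy–Schwarz inequality and (1.1) yield $1\le\Theta(q)\,\bar a$. $\square$

*Proof of Theorem 1.4.* By the two lemmas, $\kappa g\le\mathcal L(q)\Theta(q)/(2\pi)$. On $(0,1/3)$, the function $\mathcal L$ decreases and $\Theta$ increases. Evaluating at the endpoints gives the following upper bounds.

| Range of $q$ | $\mathcal L$ | $\Theta$ | Product |
|---|---|---|---|
| $[10^{-5},10^{-3}]$ | 11.52 | 1.01 | 11.7 |
| $[10^{-3},0.04]$ | 6.91 | 1.53 | 10.6 |
| $[0.04,0.09]$ | 3.26 | 3.36 | 11.0 |
| $[0.09,0.1]$ | 2.51 | 4.04 | 10.2 |

Each product is less than $4\pi$. So $\kappa g<2$ for $p\in[0.9,0.99999]$.

On the other hand, $g\ge1/(2\pi)$ for every $p$, and Lemma 4.1 gives $\kappa\ge c_0/10\to\infty$ as $p\to1$. Hence $\kappa g>2$ for $p$ close enough to $1$. $\square$
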